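\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathpazo}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\gra}{\operatorname{gra}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\zer}{\operatorname{zer}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

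\title{Asymptotic expansions for the Douglas--Rachford algorithm
and other semialgebraic nonexpansive iterations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
When a sum of two monotone operators has no zero, the Douglas--Rachford
iterates diverge. They are well understood only if the infimal displacement
vector is attained, and this already fails for semidefinite programs.
We describe the iterates and their shadows, up to a bounded error, for every
semialgebraic problem. The description rests on a general theorem: all orbits
of a semialgebraic map on $\RR^d$ that is nonexpansive in some norm stay at
bounded distance from one finite linear combination of rational powers of
$n,\log n,\log\log n,\dots$, with at most $d$ nested logarithms.
This extends Kohlberg's theorem on piecewise affine maps, proves the cosmic
convergence conjecture for semialgebraic maps, and reduces the $O(\log n)$
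error in the Bewley--Kohlberg expansion for stochastic games to $O(1)$.
For two semialgebraic convex sets whose gap is not attained, we find the exact
rate at which the shadows escape. Examples show that logarithms of every depth
occur and that the bounded error need not converge.
\end{abstract}

\section{Introduction}

Our setting is
\begin{equation*}
\boxed{X=\RR^d,}
\end{equation*}
equipped with the standard inner product $\ip{\cdot}{\cdot}$ and the Euclidean
norm $|\cdot|$. A set is \emph{semialgebraic} if it is a finite union of sets
defined by finitely many polynomial equations and inequalities. An operator,
single-valued or not, is semialgebraic if its graph is. The operators that
arise from linear, quadratic, second-order cone and semidefinite programs are
all of this kind.

Consider two maximally monotone operators $A$ and $B$ on $X$, and write
$J_A:=(\Id+A)^{-1}$ and $R_A:=2J_A-\Id$. The Douglas--Rachford algorithm
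\cite{LM} looks for a zero of $A+B$ by iterating
\begin{equation}\label{e:T}
\boxed{T:=\Id-J_A+J_BR_A.}
\end{equation}
This operator is firmly nonexpansive, and $\zer(A+B)=J_A(\Fix T)$; see
\cite{BC}. If a zero exists, then the \emph{governing sequence}
$(T^nx)_{n\in\NN}$ converges, and the \emph{shadow sequence}
$(J_AT^nx)_{n\in\NN}$ converges to a zero. Otherwise $|T^nx|\to\infty$.
In both cases (see \cite{Pazy} and \cite{BBR})
\begin{equation}\label{e:pazy}
T^nx/n\to-v\quad\text{and}\quad T^nx-T^{n+1}x\to v,
\qquad\text{where } v:=P_{\overline{\ran}(\Id-T)}0.
\end{equation}

Bauschke and Moursi \cite{BM16} proved that the shadows converge when $A$ and
$B$ are the normal cone operators of two affine subspaces, even disjoint ones.
Their method is to subtract the drift and study $T^nx+nv$. They later treated
two convex sets \cite{BM17}, completing the analysis begun in \cite{BCL}, and
two convex functions \cite{BM23}. These results assume that $v\in\ran(\Id-T)$,
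which gives $T^nx=-nv+O(1)$.

Much less is known without this assumption. The limits \eqref{e:pazy} yield
certificates of strong infeasibility when $v\neq0$ \cite{BL,LRY}, and objective
values are studied in \cite{RLY}. But when $v=0$, as for two disjoint sets at
distance zero, \eqref{e:pazy} gives neither the speed nor the direction of
divergence. Bauschke, Douglas and Moursi \cite{BDM} conjectured that
$T^nx/|T^nx|$ converges for every nonexpansive $T$ without fixed points
(\emph{cosmic convergence}). Ryu \cite{Ryu} showed that this is false in
general, so some restriction on $T$ is needed.

The same question arises in dynamic programming, where the norm is not
Euclidean. Kohlberg \cite{Kohlberg} proved that a piecewise affine
nonexpansive map has an invariant half-line, so that $T^nx=nu+O(1)$ for some
$u$. For semialgebraic nonexpansive maps, Neyman \cite{Neyman} proved that
$T^nx=nu+o(n)$, and Bolte, Gaubert and Vigeral \cite{BGV} improved the error
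to $O(n^{1-\theta})$ for some $\theta>0$. The closest result to ours is that
of Bewley and Kohlberg \cite{BK}: if $T$ is the Shapley operator of a finite
stochastic game, then $T^n0$ is a polynomial in a fractional power of $n$, up
to an error $O(\log n)$. Expansions in iterated logarithms with bounded error
were found by Soudry et al.\ \cite{Soudry} for a particular iteration that is
not semialgebraic, namely gradient descent on separable data with an
exponentially tailed loss.

We determine the whole drift, for every semialgebraic nonexpansive map. Set
$L_0(t):=t$ and $L_{k+1}(t):=\log L_k(t)$. By a \emph{Puiseux polynomial} we
mean a finite, possibly empty, sum $p(t)=\sum_jt^{q_j}u_j$ with vector
coefficients $u_j$ and rational exponents $q_j\in\left]0,1\right]$. A
\emph{log-Puiseux sum of depth $r$} is a function
\begin{equation}\label{e:sum}
\gamma(t)=p_0(t)+p_1(\log t)+p_2(\log\log t)+\cdots+p_r(L_r(t)),
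\end{equation}
where $p_0,\dots,p_r$ are Puiseux polynomials. Our results are as follows.

\begin{itemize}
\item[\textbf{R1}] If $T\colon X\to X$ is semialgebraic and nonexpansive in
some norm, then there is a unique log-Puiseux sum $\gamma$ of depth $d$ with
\[
(\forall x\in X)\qquad T^nx=\gamma(n)+O(1)
\]
(see Theorem~\ref{t:main}). If $\Fix T=\varnothing$, then $T^nx/n^q$ has a
nonzero limit for some rational $q>0$, so cosmic convergence holds.
\item[\textbf{R2}] For semialgebraic $A$ and $B$, the shadows have an
expansion of the same form. Thus they are either bounded, or they tend to
infinity in a fixed direction at an exact rate (see Theorem~\ref{t:DR}). No
feasibility, attainment or duality assumption is made.
\item[\textbf{R3}] For two semialgebraic convex sets we settle the case not
covered by \cite{BM16,BM17}, in which the gap is not attained. The shadows
then escape like $n^{1/(1+\beta)}$, where $\beta$ measures how fast the gap is
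approached at infinity. If the gap is zero, we also find the constant, and the
iterates produce a separating hyperplane (see Theorem~\ref{t:sets}).
\item[\textbf{R4}] Logarithms of every depth occur, even for a hyperplane and
a convex set (see Example~\ref{ex:logs}). The $O(1)$ term need not converge
(see Example~\ref{ex:rot}).
\end{itemize}

\subsection*{Organization}
Section~\ref{s:semi} provides the tools from semialgebraic geometry. In
Section~\ref{s:nonexp} we prove \textbf{R1} in two steps. We first construct
$p_0$ term by term. We then view the operator from the moving point $p_0(t)$,
in the time $\log t$. This produces a new semialgebraic operator whose graph
has more translation symmetries, so the procedure can be repeated only $d$
times. Section~\ref{s:DR} treats the Douglas--Rachford algorithm. The longer
computations for the examples are in the appendices.

\subsection*{Notation}
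For a nonempty closed convex set $C$, we write $P_C$, $N_C$ and $\rec C$ for
its projector, normal cone operator and recession cone. Distances and nearest
points are always Euclidean. For $S\subseteq\RR\times\RR^N$ we put
$S_t:=\{y\mid(t,y)\in S\}$. A \emph{curve} is a map defined for all large real
$t$, and a dot denotes its derivative. Statements about curves, including
integrability, refer to large $t$.

\section{Semialgebraic curves and families}\label{s:semi}

We begin with the standard results on which the paper relies.

\begin{fact}\label{f:sa}
{\rm(See \cite{BCR,vdD,DM}.)}
\begin{enumerate}
\item A set defined by a first-order formula from semialgebraic sets is
semialgebraic. A semialgebraic family of nonempty sets has a semialgebraic
selection.
\item A semialgebraic curve has a convergent expansion
$\sum_{j\le j_0}t^{j/K}c_j$, with $K$ a positive integer, which may be
differentiated term by term.
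\item For any ordering of the coordinates, a semialgebraic set is a finite
disjoint union of semialgebraic cells of class $C^3$.
\item If $S\neq\varnothing$ is semialgebraic, then
$\dim(\overline S\smallsetminus S)<\dim S$.
\end{enumerate}
\end{fact}

We call a curve \emph{tame} if it is definable in $(\RR,+,\cdot,\exp)$.
Semialgebraic curves and log-Puiseux sums are tame. If $z$ is tame, then so
are $\dot z$, $z\circ\log$, and $G(t,z(t))$ for semialgebraic $G$.

\begin{fact}\label{f:tame}
{\rm(See \cite{Wilkie} and \cite{DM}.)}
Each coordinate of a tame curve $z$ is eventually $C^2$ and monotone.
Consequently:
\begin{enumerate}
\item If $z$ is bounded, then $z$ converges and $\dot z$ is integrable.
\item If $z=O(t)$, then $\dot z$ is bounded.
\item If $z$ is integrable, then $z\to0$ and $\sum_n|z(n)|<\infty$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{l:family}
Let $G\colon\left]t_0,\infty\right[\times X\to X$ be semialgebraic. Suppose
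that the maps $G(t,\cdot)$ have a common Lipschitz constant and that
$G(t,0)=O(1)$. Then $G_\infty:=\lim_{t\to\infty}G(t,\cdot)$ exists pointwise,
and it is semialgebraic and Lipschitz. Moreover, there is $\varepsilon>0$ such
that, for large $t$,
\[
|y|\le t^{\varepsilon}\quad\Rightarrow\quad
|G(t,y)-G_\infty(y)|\le t^{-\varepsilon}.
\]
\end{lemma}
\begin{proof}
Each curve $G(\cdot,y)$ is bounded and semialgebraic, so it converges. The
limit map is semialgebraic by Fact~\ref{f:sa}(i). The common Lipschitz
constant passes to the limit and makes the convergence uniform on bounded
sets. Hence
\[
\tau(R):=\inf\big\{\tau>t_0\ \big|\ |G(t,y)-G_\infty(y)|\le1/R
\text{ whenever } t\ge\tau\text{ and }|y|\le R\big\}
\]
is finite for each $R>0$. As $\tau$ is semialgebraic, there is a positive
integer $K$ with $\tau(R)<R^K$ for large $R$. Take $\varepsilon=1/K$ and
$R=t^{\varepsilon}$.
\end{proof}

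The functions $L_k^q$, with $q>0$, tend to infinity at pairwise different
rates. So a log-Puiseux sum with a nonzero coefficient equals
$L_k(t)^q(u+o(1))$ for some $k$, $q$ and $u\ne0$. In particular, a sequence is
within $O(1)$ of at most one log-Puiseux sum.

\begin{lemma}\label{l:image}
Let $\Phi\colon X\to X$ be semialgebraic and Lipschitz, and let $\gamma$ be a
log-Puiseux sum of depth $r$. Then $\Phi\circ\gamma=\sigma+O(1)$ for some
log-Puiseux sum $\sigma$ of depth $r$.
\end{lemma}
\begin{proof}
We use induction on $r$, starting from the trivial case $r=-1$, in which
$\gamma=0$. Write $\gamma=p_0+\gamma_1\circ\log$, with $\gamma_1$ of depth
$r-1$. The curve $\Phi\circ p_0$ is semialgebraic and $O(t)$, so it equals
$\tilde p+O(1)$ for a Puiseux polynomial $\tilde p$. Apply
Lemma~\ref{l:family} to $G(t,y):=\Phi(p_0(t)+y)-\tilde p(t)$. Since
$\gamma_1(\log t)=O(\log t)$, we obtain
\[
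\Phi(\gamma(t))=\tilde p(t)+G_\infty(\gamma_1(\log t))+o(1).
\]
The induction hypothesis applies to $G_\infty\circ\gamma_1$.
\end{proof}

The next result will show that our construction of $p_0$ stops. It plays the
role of the bound on denominators in the Newton polygon method for
differential equations (compare \cite{GS}). The derivative estimate in Step~3
is a device familiar from the work of Yomdin and Gromov \cite{Gromov}.

\begin{proposition}\label{p:chord}
Let $\Gamma\subseteq\RR\times\RR^N$ be closed and semialgebraic. Let
$q_0>q_1>\cdots$ be an infinite sequence of positive rationals, let
$(c_j)_{j\in\NN}$ lie in $\RR^N$, and set $P_k(t):=\sum_{j<k}t^{q_j}c_j$.
Suppose that
\[
(\forall k\in\NN)\qquad\dist(P_k(t),\Gamma_t)=O(t^{q_k}).
\]
Then some $c_j$ lies in the closure of
$\bigcup_t\RR\cdot(\Gamma_t-\Gamma_t)$.
\end{proposition}
\begin{proof}
Call a semialgebraic set $S\subseteq\Gamma$ \emph{persistent} if for every $k$
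there is a semialgebraic curve $Q_k$ with
\begin{equation}\label{e:Qk}
Q_k(t)\in S_t\quad\text{and}\quad Q_k-P_k=O(t^{q_k}).
\end{equation}
Selecting nearest points shows that $\Gamma$ is persistent. A curve that
serves for one index serves for all smaller ones. Also, a semialgebraic curve
eventually stays in one member of any finite semialgebraic cover. Hence,
\emph{if a persistent set is a finite union of semialgebraic sets, then one of
them is persistent}. Let $m+1\ge1$ be the least dimension of a persistent set.

\emph{Step 1: a good persistent set.}
By Fact~\ref{f:sa}(iii), with $t$ as the first coordinate, there is a
persistent $C^3$ cell $S'$ of dimension $m+1$. The function $t$ is not
constant on this cell, so it is a submersion, and the nonempty fibres $S'_t$
are $m$-dimensional manifolds. Every $m$-dimensional subspace of $\RR^N$ is
the graph, over some $m$ coordinates, of a matrix with entries in $[-1,1]$:
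choose a minor of largest absolute value and use Cramer's rule. Thus, on a
persistent subset $S''$ of $S'$, the same $m$ coordinates work for the tangent
spaces of all fibres. Reorder the coordinates so that these come first, and
write points of $\RR^N$ as $(x,y)\in\RR^m\times\RR^{N-m}$.

The projection $(t,x,y)\mapsto(t,x)$ is locally injective on $S''$. So each
$(m+1)$-dimensional cell in a decomposition of $S''$, for the new ordering, is
a graph over an open set. This gives a persistent set
\[
S=\{(t,x,\varphi(t,x))\mid(t,x)\in\Omega\},
\]
where $\Omega\subseteq\RR\times\RR^m$ is open and $\varphi$ is $C^3$. The
manifolds $S\subseteq S'$ have the same dimension, and therefore the same
tangent spaces. Hence $|\partial_i\varphi_l|\le1$ for all $i$ and $l$, where
$\partial_i:=\partial/\partial x_i$. After one more decomposition of $\Omega$,
we may assume that each $\partial_h^2\partial_i\varphi_l$ has constant sign on
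$\Omega$. The new cell $\Omega$ is again open, by the minimality of $m$. Fix
curves $Q_k=(x_k,\varphi(t,x_k))$ as in \eqref{e:Qk}.

\emph{Step 2: the curves stay far from the boundary.}
Let $\rho_k(t)\in\left]0,\infty\right]$ be the distance from $x_k(t)$ to
$\RR^m\smallsetminus\Omega_t$. Suppose that $\rho_k=O(t^{q_k})$ for every $k$.
Select semialgebraically a point $x_k'(t)\notin\Omega_t$ nearest to $x_k(t)$.
The segment $\left[x_k(t),x_k'(t)\right[$ lies in $\Omega_t$. Along it,
$\varphi(t,\cdot)$ has a Lipschitz constant independent of $t$, and hence a
limit $y_k'(t)$ at $x_k'(t)$. Then
\[
(t,x_k',y_k')\in\overline S\smallsetminus S\subseteq\Gamma
\quad\text{and}\quad (x_k',y_k')-Q_k=O(t^{q_k}).
\]
So $\overline S\smallsetminus S$ is persistent, which contradicts the
minimality of $m$ by Fact~\ref{f:sa}(iv). Therefore
$\rho_{k_0}(t)/t^{q_{k_0}}\to\infty$ for some $k_0$.

\emph{Step 3: linearization.}
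Put $\theta:=\lim q_j$ and $R:=t^{q_{k_0}}$. Since $\theta<q_{k_0}$, we can
fix $k>k_0$ with $2q_k-q_{k_0}<\theta$. We have $x_k-x_{k_0}=O(R)$, so
$\Omega_t$ contains the closed ball of radius $2R$ about $x_k(t)$. If
$|x-x_k(t)|\le R$, then the function $\partial_i\varphi_l(t,\cdot)$ is convex
or concave on the segment of length $2R$ centred at $x$ and parallel to the
$h$th axis. Its values lie in $[-1,1]$, so
$|\partial_h\partial_i\varphi_l(t,x)|\le2/R$.

Set $D(t):=\partial_x\varphi(t,x_k(t))$ and $\Lambda(t)(x,y):=y-D(t)x$. These
are bounded semialgebraic curves of matrices, with limits $D_\infty$ and
$\Lambda_\infty$. For $j\ge k$ we have $x_j-x_k=O(t^{q_k})=o(R)$, and Taylor's
formula gives $\Lambda(Q_j-Q_k)=O(t^{2q_k}/R)=O(t^\theta)$. By \eqref{e:Qk},
\begin{equation}\label{e:linear}
(\forall j\ge k)\qquad\Lambda(P_j-Q_k)=O(t^{q_j}).
\end{equation}

\emph{Step 4: a new denominator.}
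Choose $K$ such that $K^{-1}\mathbb Z$ contains $q_0,\dots,q_k$ and all
exponents in the expansions of $\Lambda$ and $Q_k$. The set
$K^{-1}\mathbb Z\cap[0,q_0]$ is finite, so there is a first index $j>k$ with
$q_j\notin K^{-1}\mathbb Z$. For the index $j+1$, \eqref{e:linear} reads
\[
\Lambda(P_j-Q_k)+t^{q_j}\Lambda c_j=O(t^{q_{j+1}}).
\]
All exponents of the first summand lie in $K^{-1}\mathbb Z$. So the
coefficient of $t^{q_j}$ on the left is $\Lambda_\infty c_j$, and it must
vanish. Thus $c_j=(\xi,D_\infty\xi)=\lim_{t\to\infty}(\xi,D(t)\xi)$ for some
$\xi\in\RR^m$. Finally, $(\xi,D(t)\xi)$ is tangent to $S_t$, so it is a limit
of elements of $\RR\cdot(\Gamma_t-\Gamma_t)$.
\end{proof}

\section{Semialgebraic nonexpansive operators}\label{s:nonexp}

In this section $\|\cdot\|$ is an arbitrary norm on $X$. An operator
$M\colon X\rightrightarrows X$ is \emph{accretive} if every
$(y,y^*)\in\gra M-\gra M$ satisfies
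\begin{equation}\label{e:accr}
(\forall\lambda>0)\qquad\|y\|\le\|y+\lambda y^*\|.
\end{equation}
It is \emph{m-accretive} if, in addition, $\ran(\Id+M)=X$. In that case
$\gra M$ is closed, and $J_{\lambda M}=(\Id+\lambda M)^{-1}$ is everywhere
defined and nonexpansive for each $\lambda>0$. If $T\colon X\to X$ is
nonexpansive, then $\Id-T$ is m-accretive. (See \cite{Barbu} for these facts.)
Our induction leads to set-valued operators, so we assume that
\begin{equation*}
\boxed{M\colon X\rightrightarrows X\text{ is m-accretive and semialgebraic.}}
\end{equation*}
We look for approximate solutions of $-\dot z\in Mz$. The idea of finding one
in fractional powers of $t$ is due to Bewley and Kohlberg \cite{BK}, who used
it for Shapley operators.

\begin{proposition}[\textbf{the power scale}]\label{p:power}
There are a Puiseux polynomial $p$ and a semialgebraic curve $(z,a)$ in
$\gra M$ such that
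\begin{equation}\label{e:power}
z=p+O(1)\quad\text{and}\quad a=-\dot p+O(1/t).
\end{equation}
\end{proposition}
\begin{proof}
The set $\Gamma:=\{(t,z,ta)\mid t\ge1,\ (z,a)\in\gra M\}$ is closed and
semialgebraic. For a Puiseux polynomial $p$, put $\hat p:=(p,-t\dot p)$ and
$\delta_p(t):=\dist(\hat p(t),\Gamma_t)$. The function $\delta_p$ is
semialgebraic and $O(t)$. It suffices to find $p$ for which $\delta_p$ is
bounded. Suppose that there is none. Then each $\delta_p$ has exact order
$t^{q(p)}$ for some rational $q(p)\in\left]0,1\right]$.

Fix $p$ and write $q=q(p)$. Let $(z',ta')$ be a point of $\Gamma_t$ nearest to
$\hat p(t)$. Let $(z,a)$ be the unique point of $\gra M$ with
\begin{equation}\label{e:newton}
z+(t/q)a=p-(t/q)\dot p.
\end{equation}
It depends semialgebraically on $t$. By accretivity,
\[
\|z-z'\|\le\|z-z'+(t/q)(a-a')\|=\|p-z'-(t\dot p+ta')/q\|=O(t^q).
\]
Hence $z-p=t^q(w+o(1))$ for some $w\in X$, and \eqref{e:newton} gives
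\[
(z,ta)=\hat p+t^q(w,-qw)+o(t^q)=\widehat{p+t^qw}+o(t^q).
\]
So $q(p+t^qw)<q(p)$. In particular $w\ne0$.

Starting from $p=0$ and repeating this step, we obtain sequences $(q_j)$ and
$c_j=(w_j,-q_jw_j)$, with $w_j\ne0$, to which Proposition~\ref{p:chord}
applies. All elements of $\RR\cdot(\Gamma_t-\Gamma_t)$ satisfy \eqref{e:accr},
which is a closed condition. So some $c_j$ satisfies it too. Taking
$\lambda=1/q_j$ gives $w_j=0$, a contradiction.
\end{proof}

Fix $p$ as in Proposition~\ref{p:power}, and define m-accretive operators
$M_t$ by
\begin{equation}\label{e:Mt}
\gra M_t:=\big\{\big(z-p(t),\,t(a+\dot p(t))\big)\ \big|\ (z,a)\in\gra M\big\}.
\end{equation}
By \eqref{e:power}, there is a bounded curve $(w(t),b(t))\in\gra M_t$. Since
$J_{M_t}(w+b)=w$, we have $J_{M_t}0=O(1)$. So Lemma~\ref{l:family} applies to
$G(t,y):=J_{M_t}y$. Define $M_\infty$ by
\[
\gra M_\infty:=\{(G_\infty y,\,y-G_\infty y)\mid y\in X\}.
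\]
Because $J_{M_t}\to G_\infty$ uniformly on bounded sets,
\begin{equation}\label{e:limit}
\gra M_\infty=\{\text{limits of convergent curves }(w(t),b(t))\in\gra M_t\}.
\end{equation}
Hence $M_\infty$ is accretive. By construction it is also semialgebraic and
m-accretive, with $J_{M_\infty}=G_\infty$.

To see that $M_\infty$ is simpler than $M$, we use the linear space
\[
\lin M:=\{\ell\in X\times X\mid\gra M+\RR\ell\subseteq\gra M\}.
\]
Its elements satisfy \eqref{e:accr}. So it contains no vector $(u,-u)$ with
$u\neq0$, and therefore $\dim\lin M\le d$.

\begin{proposition}[\textbf{gain of symmetry}]\label{p:sym}
At least one of the following holds:
\begin{enumerate}
\item $p(t)=tu$ for some $u\in X$, possibly zero, with $(u,0)\in\lin M$.
\item $\dim\lin M_\infty>\dim\lin M$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $E_0:=\{y\mid(y,0)\in\lin M\}$, and let $E_1$ be the projection of
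$\lin M$ onto the second factor. Then $\dim E_0+\dim E_1=\dim\lin M$. The set
$\gra M_t$ is invariant under translation by $(y,0)$ for $y\in E_0$, and by
$(y/t,y^*)$ for $(y,y^*)\in\lin M$. So \eqref{e:limit} gives
\begin{equation}\label{e:old}
E_0\times E_1\subseteq\lin M_\infty.
\end{equation}

Assume that (i) fails. If the coefficient of $t^1$ in $p$ lies in $E_0$, let
$\tilde p$ be $p$ with that term removed. Otherwise let $\tilde p:=p$. Then
$\tilde p\ne0$, and its leading term $t^qu$ satisfies
\begin{equation}\label{e:alt}
q<1\quad\text{or}\quad u\notin E_0.
\end{equation}
Moreover, \eqref{e:Mt} remains true with $z-\tilde p(t)$ in place of $z-p(t)$.

A shift of time gives one more symmetry. Let $c\in\RR$ and
$t':=t+ct^{1-q}/q$. Then $t'/t\to1$. The derivative of $\tilde p$ is
$t^{q-1}(qu+o(1))$, and the second derivatives of $p$ and $\tilde p$ both
equal $t^{q-2}(q(q-1)u+o(1))$. Integrating from $t$ to $t'$ yields
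\[
\tilde p(t')-\tilde p(t)\to cu\quad\text{and}\quad
t(\dot p(t)-\dot p(t'))\to c(1-q)u.
\]
Let $(w(t),b(t))\in\gra M_t$ converge to a given point $(\bar w,\bar b)$ of
$\gra M_\infty$. Using \eqref{e:Mt} first at $t'$ and then at $t$, we find
that
\[
\Big(w(t')+\tilde p(t')-\tilde p(t),\ \
\frac t{t'}\,b(t')+t(\dot p(t)-\dot p(t'))\Big)\in\gra M_t.
\]
In the limit, $(\bar w+cu,\bar b+c(1-q)u)\in\gra M_\infty$. Thus
$(u,(1-q)u)\in\lin M_\infty$.

If $u\in E_0$, then $q<1$ by \eqref{e:alt} and $(u,0)\in\lin M_\infty$ by
\eqref{e:old}. This would give $(u,-u)\in\lin M_\infty$, which is impossible.
So $u\notin E_0$, and the inclusion \eqref{e:old} is strict.
\end{proof}

\begin{proposition}[\textbf{all scales}]\label{p:all}
Set $r:=d-\dim\lin M$. There is a tame curve $(z,a)$ in $\gra M$ such that
$\dot z+a$ is integrable and $z=\gamma+O(1)$, where $\gamma$ is a log-Puiseux
sum \eqref{e:sum} of depth $r$ with $p_0=p$.
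\end{proposition}
\begin{proof}
Suppose first that Proposition~\ref{p:sym}(i) holds, as it must when $r=0$.
For the curve in \eqref{e:power}, the point $(z-tu,a)$ lies in $\gra M$ and
converges to some $(c,-u)\in\gra M$. Then the curve $(c+tu,-u)$ has the
required properties.

Suppose now that Proposition~\ref{p:sym}(ii) holds. By induction on $r$, there
is a tame curve $(w,b)$ in $\gra M_\infty$ such that $\dot w+b$ is integrable
and $w=\gamma_1+O(1)$, with $\gamma_1$ of depth $r-1$. By Fact~\ref{f:tame},
$\dot w$ and $b$ are bounded. Hence $y(t):=w(\log t)+b(\log t)=O(\log t)$, and
Lemma~\ref{l:family} gives
\[
e(t):=J_{M_t}y(t)-w(\log t)=J_{M_t}y(t)-J_{M_\infty}y(t)=O(t^{-\varepsilon}).
\]
We have $(w(\log t)+e(t),\,b(\log t)-e(t))\in\gra M_t$. By \eqref{e:Mt}, the
tame curve
\[
z(t):=p(t)+w(\log t)+e(t),\qquad a(t):=-\dot p(t)+\frac{b(\log t)-e(t)}t
\]
lies in $\gra M$. Clearly $z=p+\gamma_1\circ\log+O(1)$. Finally,
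\[
\dot z(t)+a(t)=\frac{(\dot w+b)(\log t)}t+\dot e(t)-\frac{e(t)}t.
\]
The first term is integrable by the substitution $s=\log t$, the second by
Fact~\ref{f:tame}(i), and the third because $e=O(t^{-\varepsilon})$.
\end{proof}

We can now prove the central theorem of the paper.

\begin{theorem}[\textbf{expansion of the orbits}]\label{t:main}
Let $T\colon X\to X$ be semialgebraic and nonexpansive with respect to
$\|\cdot\|$. Then there are unique Puiseux polynomials $p_0,\dots,p_d$ such
that, for every $x\in X$,
\begin{equation}\label{e:main}
T^nx=\gamma(n)+O(1),\qquad\text{where}\quad
\gamma(t):=\sum_{k=0}^dp_k(L_k(t)).
\end{equation}
Moreover:
\begin{enumerate}
\item There is $c\in X$ such that $\|T^nx-\gamma(n)-c\|$ converges for every
$x\in X$.
\item There is a semialgebraic curve $z$ with $z=p_0+O(1)$ and
$z-Tz=-\dot p_0+O(1/t)$.
\item If $\Fix T=\varnothing$, then there are a rational
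$q\in\left]0,1\right]$ and $u\neq0$ such that $T^nx/n^q\to u$ for every
$x\in X$. In particular, $T^nx/\|T^nx\|\to u/\|u\|$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Proposition~\ref{p:all} to $M=\Id-T$, and call the resulting curve
$\zeta$. By Fact~\ref{f:tame}, $\zeta-\gamma$ has a limit $c$, the curve
$\dot\zeta$ is bounded, and $\ddot\zeta$ is integrable. Together with
Fact~\ref{f:tame}(iii), this shows that
\[
\varepsilon_n:=\|\zeta(n+1)-T\zeta(n)\|
\le\int_n^{n+1}\|\ddot\zeta(t)\|\,dt+\|\dot\zeta(n)+M\zeta(n)\|
\]
is summable. Since $T$ is nonexpansive,
\[
\|T^{n+1}x-\zeta(n+1)\|\le\|T^nx-\zeta(n)\|+\varepsilon_n.
\]
So $\|T^nx-\zeta(n)\|$ converges. This proves (i) and \eqref{e:main}.
Uniqueness was noted before Lemma~\ref{l:image}.

(ii): This is \eqref{e:power}, because $p_0=p$.

(iii): If $p_0=0$, then the curve in (ii) converges to a fixed point of $T$.
So $p_0\ne0$, and we let $t^qu$ be its leading term.
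\end{proof}

\begin{corollary}[\textbf{stochastic games}]
Consider a zero-sum stochastic game with $d$ states and finitely many actions.
Let $V_n\in\RR^d$ be the value of the $n$-stage game, with the stage payoffs
summed. Then $V_n=\gamma(n)+O(1)$ for a log-Puiseux sum $\gamma$ of depth $d$.
\end{corollary}
\begin{proof}
We have $V_n=\Psi^n0$, where the Shapley operator $\Psi$ is semialgebraic and
nonexpansive in the maximum norm; see, e.g., \cite{BGV,Neyman}.
\end{proof}

The term left undetermined in \cite{BK} need not be a multiple of $\log n$.

\begin{example}\label{ex:game}
Consider the absorbing game
\[
\begin{pmatrix}0&0&1\\0&1&-1^*\\1&0^*&0\end{pmatrix},
\]
in which the row player maximizes, and a starred payoff, once reached, is
received at that stage and at all later ones. Its $n$-stage value satisfies
$V_n\sim\sqrt{2\log n}$.
\end{example}
\begin{proof}
The computation is in Appendix~A.
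\end{proof}

\section{The Douglas--Rachford operator for semialgebraic problems}\label{s:DR}

For the rest of the paper,
\begin{equation*}
\boxed{A\text{ and }B\text{ are maximally monotone and semialgebraic,}}
\end{equation*}
and $T$ and $v$ are given by \eqref{e:T} and \eqref{e:pazy}. The maps $J_A$
and $T$ are semialgebraic and nonexpansive in the Euclidean norm.

\begin{theorem}[\textbf{Douglas--Rachford algorithm for semialgebraic
operators}]\label{t:DR}
The following hold, with all expansions, exponents and limits independent of
the starting point $x\in X$.
\begin{enumerate}
\item There are log-Puiseux sums $\gamma$ and $\sigma$ of depth $d$ such that
\[
T^nx=\gamma(n)+O(1)\quad\text{and}\quad J_AT^nx=\sigma(n)+O(1).
\]
\item Either $(J_AT^nx)_{n\in\NN}$ is bounded, or $J_AT^nx/L_k(n)^q$ has a
nonzero limit for some $k\le d$ and some rational $q\in\left]0,1\right]$.
\item If $\zer(A+B)=\varnothing$, then for some rational
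$q\in\left]0,1\right]$ we have
\[
n^{-q}\big(J_AT^nx,\ T^nx-J_AT^nx\big)\to(u_1,u_2)\ne(0,0),
\]
and $\sup\ip{u_1}{\ran A+\ran B}+\sup\ip{u_2}{\dom A-\dom B}\le-|v|^2$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i): Use Theorem~\ref{t:main}, and Lemma~\ref{l:image} with $\Phi=J_A$.

(ii): If $\sigma\ne0$, take its leading term.

(iii): We have $\Fix T=\varnothing$, so $T^nx/n^q\to u\ne0$ by
Theorem~\ref{t:main}(iii). Then $\sigma(n)=O(n^q)$, so $\sigma(n)/n^q$ has a
limit $u_1$. Put $u_2:=u-u_1$. By \eqref{e:pazy}, either $v=0$, or $q=1$ and
$u=-v$. In both cases $\ip vu=-|v|^2$.

Write $a_n:=J_AT^nx$, $a_n^*:=T^nx-a_n$, $e_n:=T^nx-T^{n+1}x$,
$b_n:=a_n-e_n$ and $b_n^*:=e_n-a_n^*$. Then $(a_n,a_n^*)\in\gra A$,
$(b_n,b_n^*)\in\gra B$, and
$\ip{a_n}{a_n^*}+\ip{b_n}{b_n^*}=\ip{e_n}{T^{n+1}x}$. For
$(y,y^*)\in\gra A$ and $(w,w^*)\in\gra B$, monotonicity and $e_n\to v$ give
\[
0\le\frac{\ip{a_n-y}{a_n^*-y^*}+\ip{b_n-w}{b_n^*-w^*}}{n^q}
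\to\ip vu-\ip{u_1}{y^*+w^*}-\ip{u_2}{y-w}.\qedhere
\]
\end{proof}

We turn to the feasibility problem. Let $U$ and $V$ be nonempty closed convex
semialgebraic subsets of $X$, and let
\begin{equation*}
\boxed{A=N_U,\qquad B=N_V,\qquad T=\Id-P_U+P_V(2P_U-\Id).}
\end{equation*}

\begin{fact}\label{f:sets}
{\rm(See \cite{BCL} and \cite[Theorem~4.5]{BM17}.)}
We have $v=P_{\overline{U-V}}0$. If $v\in U-V$, then for every $x\in X$ the
sequence $(P_UT^nx)_{n\in\NN}$ converges to a point of $U\cap(v+V)$.
\end{fact}

In the remaining case $v\notin U-V$, define, for large $R$,
\[
\omega(R):=\min\Big\{\sqrt{|y-y'|^2-|v|^2}\ \Big|\
y\in U,\ y'\in V,\ |y|\le R\Big\}.
\]
This function is positive and semialgebraic, and it tends to $0$. Hence
\begin{equation}\label{e:beta}
\omega(R)\sim\kappa R^{-\beta}
\end{equation}
for some $\kappa>0$ and some rational $\beta>0$. In \cite{BM16} the rate of
the shadows is governed by the Friedrichs angle. Here it is governed by
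$\beta$.

\begin{theorem}[\textbf{two sets whose gap is not attained}]\label{t:sets}
Suppose that $v\notin U-V$. Then there is a nonzero $u_1\in\rec U\cap\rec V$
such that
\[
(\forall x\in X)\qquad n^{-1/(1+\beta)}P_UT^nx\to u_1.
\]
If $v=0$, then also $n^{-1/(1+\beta)}(T^nx-P_UT^nx)\to u_2$, where
$u_2\perp u_1$,
\[
|u_1|^{1+\beta}=\kappa(1+\beta)\sqrt\beta,\qquad
|u_2|=|u_1|/\sqrt\beta,\qquad \sup\ip{u_2}U\le\inf\ip{u_2}V.
\]
\end{theorem}
\begin{proof}
Let $z$ be the curve in Theorem~\ref{t:main}(ii). Since
$T^nx=z(n)+O(\log n)$, it suffices to study the semialgebraic curves
\[
a:=P_Uz,\qquad a^*:=z-a,\qquad e:=z-Tz,\qquad b:=a-e=P_V(2a-z).
\]
We have $a^*\in N_U(a)$ and $e-a^*\in N_V(b)$. Adding the two normal cone
inequalities gives, for $y\in U$, $y'\in V$ and $g:=y-y'$,
\begin{equation}\label{e:normal}
\ip{a^*}{g-e}+\ip e{y'-b}\le0.
\end{equation}
The function $s\mapsto\ip{a(s)}{a^*(t)}$ is maximal at $s=t$, and similarly
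for $b$. So
\begin{equation}\label{e:tangent}
\ip{\dot a}{a^*}=0\quad\text{and}\quad\ip{\dot a-\dot e}{e-a^*}=0.
\end{equation}
By Fact~\ref{f:sets}, every $g\in U-V$ satisfies
\begin{equation}\label{e:gap}
\ip v{g-v}\ge0\quad\text{and}\quad|g|^2-|v|^2=|g-v|^2+2\ip v{g-v}.
\end{equation}

\emph{Step 1: leading terms.}
By \eqref{e:pazy}, $z+tv=o(t)$ and $e\to v$. The curve $a$ is unbounded, since
otherwise $a$ and $b$ would converge and $v$ would lie in $U-V$. So there are
$q\in\left]0,1\right]$ and $(u,u_1)\ne(0,0)$ with
\[
z+tv=t^q(u+o(1))\quad\text{and}\quad a=t^q(u_1+o(1)).
\]
Both $a/t^q$ and $b/t^q$ tend to $u_1$, so $u_1\in\rec U\cap\rec V$. By
\eqref{e:gap}, $\ip va$ is bounded below, so $\ip v{u_1}\ge0$. If $q=1$, then
$u=0$, and \eqref{e:tangent} gives $\ip{u_1}{v+u_1}=0$, whence $u_1=0$.
Therefore $q<1$. Set $u_2:=u-u_1$. Then, by Theorem~\ref{t:main}(ii),
\begin{equation}\label{e:lead}
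e-v=-qt^{q-1}(u+o(1))\quad\text{and}\quad a^*=-tv+t^q(u_2+o(1)).
\end{equation}

\emph{Step 2: $u_1\neq0$.}
Put $h:=a^*+te=t^q((1-q)u-u_1+o(1))$. Substituting $a^*=h-te$ in
\eqref{e:tangent} gives
\[
(t+1)\ip{\dot e}e=\ip{\dot a/t+\dot e}h
=qt^{2q-2}\big((1-q)^2|u|^2-|u_1|^2+o(1)\big).
\]
We divide by $t+1$ and integrate from $t$ to $\infty$ to get
\begin{equation}\label{e:mu}
|e|^2-|v|^2=t^{2q-2}(\mu+o(1)),\qquad
\mu:=\frac q{1-q}\big(|u_1|^2-(1-q)^2|u|^2\big).
\end{equation}
By \eqref{e:gap} and \eqref{e:lead}, $\mu\ge q^2|u|^2$. Equivalently,
\begin{equation}\label{e:ratio}
|u_1|^2\ge(1-q)|u|^2,\quad\text{with equality if }v=0.
\end{equation}
Since $(u,u_1)\neq(0,0)$, it follows that $u_1\ne0$ and $\mu>0$.

\emph{Step 3: the exponent.}
We have $\omega(|a|)^2\le|e|^2-|v|^2$, so $\beta q\ge1-q$ by \eqref{e:beta}
and \eqref{e:mu}. Suppose that this inequality is strict. Choose $q'<q$ with
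$\beta q'>1-q$, and let $(y,y')$ attain $\omega(t^{q'})$. Then $y'=o(t^q)$,
and \eqref{e:gap} gives $g-v=o(t^{q-1})$ and $\ip v{g-v}=o(t^{2q-2})$. Also
$2\ip v{e-v}=t^{2q-2}(\mu-q^2|u|^2+o(1))$. By \eqref{e:lead},
\[
\ip{a^*}{g-e}=t^{2q-1}\big(\tfrac12(\mu-q^2|u|^2)+q\ip{u_2}u+o(1)\big).
\]
Next, $\ip v{y'-b}=\ip v{y-b-v}-\ip v{g-v}\ge-\ip v{g-v}$, and so
\[
\ip e{y'-b}\ge\ip{e-v}{y'-b}-\ip v{g-v}=t^{2q-1}\big(q\ip u{u_1}+o(1)\big).
\]
Now \eqref{e:normal} yields $\mu/2+q(1-q/2)|u|^2\le0$, which contradicts
$\mu>0$. Thus $q=1/(1+\beta)$.

\emph{Step 4: the case $v=0$.}
Here \eqref{e:tangent} gives $u_1\perp u_2$. By \eqref{e:ratio},
$|u_2|^2=q|u|^2=|u_1|^2/\beta$. Fixing $y$ and $y'$ in \eqref{e:normal},
dividing by $t^q$ and letting $t\to\infty$ gives $\ip{u_2}{y-y'}\le0$. This is
the separation property.

It remains to find $|u_1|$. Set $\nu:=\kappa|u_1|^{-\beta}$, so that
$\omega(R)\sim\nu t^{q-1}$ whenever $R\sim|u_1|t^q$. The points
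$a+qt^{q-1}u_1\in U$ and $b\in V$ differ by $-qt^{q-1}(u_2+o(1))$. Hence
$\nu\le q|u_2|$. Conversely, let $(y,y')$ attain $\omega(|u_1|t^q)$. Then
$\ip{u_1}{y'-b}\le o(t^q)$ by the Cauchy--Schwarz inequality, and
$\ip{u_2}{y'-b}\le-\ip{u_2}g=o(1)$ by separation. Thus
$\ip e{y'-b}\ge o(t^{2q-1})$, while
\[
\ip{a^*}{g-e}\ge t^{2q-1}\big(q|u_2|^2-\nu|u_2|+o(1)\big).
\]
So \eqref{e:normal} gives $\nu\ge q|u_2|$. Altogether,
$\kappa|u_1|^{-\beta}=|u_1|/((1+\beta)\sqrt\beta)$.
\end{proof}

\begin{example}[\textbf{a weakly infeasible semidefinite problem}]
In the space of symmetric $2\times2$ matrices with the Frobenius norm, let $U$
be the positive semidefinite cone and let
$V:=\{Y\mid Y_{12}=1,\ Y_{22}=0\}$. Then $v=0\notin U-V$ and
$\omega(R)\sim1/R$. Theorem~\ref{t:sets} gives, for every $x$,
\[
P_UT^nx/\sqrt{2n}\to\operatorname{diag}(1,0)\quad\text{and}\quad
T^nx/\sqrt{2n}\to\operatorname{diag}(1,-1).
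\]
\end{example}

Our last two examples concern the form of the expansion. The first shows that
the bound $d$ on the depth cannot be lowered by more than two.

\begin{example}[\textbf{logarithms of every depth}]\label{ex:logs}
Let $m\ge2$ and $X=\RR^m\times\RR$. For
$\xi=(\xi_0,\dots,\xi_{m-1})\in\left]0,\infty\right[^m$, set
\[
f(\xi):=\frac1{\xi_0}+\frac1{\xi_0^3\xi_1}+\frac1{\xi_0^3\xi_1^3\xi_2}
+\cdots+\frac1{\xi_0^3\cdots\xi_{m-2}^3\xi_{m-1}}.
\]
Let $U:=\RR^m\times\{0\}$ and let $V$ be the epigraph of $1+f$. Then, for
every $x$, the coordinates of the shadow $P_UT^nx=(\xi(n),0)$ satisfy
\[
\xi_0(n)^3\sim\tfrac32n^2,\qquad\xi_1(n)^3\sim2\log n,\qquad
\xi_k(n)^3\sim L_k(n)\quad(2\le k<m).
\]
In particular, $p_0,\dots,p_{d-2}$ in \eqref{e:main} are all nonzero.
\end{example}
\begin{proof}
The computation is in Appendix~B.
\end{proof}

\begin{example}[\textbf{the remainder need not converge}]\label{ex:rot}
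Identify $\RR^3$ with $\RR\times\mathbb C$. On
$C:=\{(s,w)\mid s\ge1,\ |w|\le1\}$, define
\[
F(s,w):=\big(-4/s,\ (s^{-3}+\mathrm is^{-2})w\big).
\]
Then $A:=F+N_C$ and $B:=0$ are maximally monotone and semialgebraic. For
$x=(1,1)$, neither remainder in Theorem~\ref{t:DR}{\rm(i)} converges.
\end{example}
\begin{proof}
The computation is in Appendix~C.
\end{proof}

\appendix

\section*{Appendix A}
\begin{proof}[Proof of Example~\ref{ex:game}]
We have $V_0=0$. Suppose that $V_n\ge0$. By the dynamic programming equation,
$V_{n+1}-V_n$ is the largest $\delta$ for which some probability vector
$(r_1,r_2,r_3)$ satisfies
\[
r_3\ge\delta,\qquad r_2\ge\delta+V_nr_3,\qquad r_1\ge\delta+(n+1+V_n)r_2.
\]
For a given $\delta>0$, the sum $r_1+r_2+r_3$ is least when all three
inequalities are equalities. Hence
\[
V_{n+1}-V_n=\frac1{2+(1+V_n)(n+2+V_n)}.
\]
So $(V_n)$ increases and $V_n=O(\log n)$. It is unbounded, because the
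harmonic series diverges. Therefore $V_{n+1}^2-V_n^2\sim2/n$, and summation
finishes the proof.
\end{proof}

\section*{Appendix B}
\begin{proof}[Proof of Example~\ref{ex:logs}]
Each term of $f$ is the exponential of a convex function, and $f\to\infty$ at
every boundary point of the orthant. So $V$ is closed, convex and
semialgebraic. By nonexpansiveness we may take $x=((1,\dots,1),0)$. We have
$T(\xi,\eta)=(0,\eta)+P_V(\xi,-\eta)$. Hence $T^nx=(\xi(n),\eta_n)$ satisfies
\[
\xi(n)=\xi(n-1)-\eta_n\nabla f(\xi(n)),\qquad
\eta_n=\eta_{n-1}+1+f(\xi(n)).
\]
All coordinates increase. So $\xi_k(n)\ge1$ and $n\le\eta_n\le(m+1)n$.

Fix $k$, and put $s_n:=\xi_k(n)$,
$\tau_n:=\eta_n(\xi_0(n)\cdots\xi_{k-1}(n))^{-3}$ and
$\Sigma_n:=\tau_1+\cdots+\tau_n$. Differentiating $f$ gives
\[
s_n^2(s_n-s_{n-1})=\tau_n(1+\varepsilon_n),\qquad
0\le\varepsilon_n\le3m/s_n^2.
\]
We claim that if $\Sigma_n\to\infty$ and $\tau_n/\Sigma_n\to0$, then
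$s_n^3\sim3\Sigma_n$. Indeed, $s_n^3-s_{n-1}^3\ge\tau_n$, so
$s_n^3\ge\Sigma_n$. Thus $\varepsilon_n\to0$ and
$1-s_{n-1}/s_n=\tau_n(1+\varepsilon_n)/s_n^3\to0$. It follows that
$s_n^3-s_{n-1}^3\sim3\tau_n$, which proves the claim.

For $k=0$ we have $\tau_n=\eta_n$, and the claim gives $\xi_0(n)\to\infty$.
Hence $f(\xi(n))\to0$, $\eta_n\sim n$ and $\xi_0(n)^3\sim3n^2/2$. For $k=1$
we get $\tau_n\sim2/(3n)$, so $\xi_1(n)^3\sim2\log n$. For $k\ge2$, induction
gives $3\tau_n\sim1/(nL_1(n)\cdots L_{k-1}(n))=\dot L_k(n)$, so
$\xi_k(n)^3\sim L_k(n)$.
\end{proof}

\section*{Appendix C}
\begin{proof}[Proof of Example~\ref{ex:rot}]
At $(s,w)\in C$, the quadratic form of the derivative of $F$, evaluated at
$(\alpha,\zeta)\in\RR\times\mathbb C$, is at least
\[
4s^{-2}\alpha^2+s^{-3}|\zeta|^2-\sqrt{13}\,s^{-3}|\alpha||\zeta|
\ge\big(4s^{-5/2}-\sqrt{13}\,s^{-3}\big)|\alpha||\zeta|\ge0.
\]
So $F$ is monotone and continuous on the closed convex set $C$, and $F+N_C$ is
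maximally monotone by \cite[Theorem~3]{Rock}. Since $B=0$, we have $T=J_A$.
The iterates $T^nx=(s_n,w_n)$ are given by
\[
s_n-4/s_n=s_{n-1},\qquad w_n=w_{n-1}/(1+s_n^{-3}+\mathrm is_n^{-2}),
\]
because these equations, with $s_n>0$, define points of $C$. Thus
$s_n^2\sim8n$. The ratio $|w_{n-1}|/|w_n|$ is $1+O(n^{-3/2})$, so $|w_n|$ has
a positive limit. The argument of $w_n$ decreases by $(1+o(1))/(8n)$ at step
$n$, so $(w_n)$ does not converge. As $(w_n)$ is bounded, the
$\mathbb C$-components of $\gamma$ and $\sigma$ vanish. The
$\mathbb C$-components of the two remainders are therefore $w_n$ and
$w_{n+1}$.
\end{proof}

\end{document}
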